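\documentclass[reqno]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ol}{\overline}
\newcommand{\csm}{c_{\mathrm{SM}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ch}{Ch}

\title{Universal polynomials count the singular fibres of general projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Integrals on Hilbert schemes of points give universal formulas for loci of fibres with prescribed singularities. Their enumerative meaning has been known under strong ampleness assumptions, or under restrictions on dimensions and coranks. We prove that for a general linear projection of an arbitrary smooth complex projective variety, no such assumption is needed. In all source and target dimensions, and for all analytic singularity types, the locus has the expected codimension, and both its degree and its Euler characteristic are universal polynomials in Chern numbers.

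In particular, the $r$-fold point formula is enumerative for every $r$ and in every dimension, and multitangent linear spaces through a general centre satisfy a G\"ottsche Conjecture with no threshold. The main step extends Mather's transversality theorem for general projections from orbits to their characteristic cycles.
\end{abstract}

\section{Results}
Let $X$ be a smooth, connected, complex projective variety of dimension $n\ge1$, embedded by a very ample linear system $V\subseteq H^0(X,L)$. Fix $m\ge 1$. A general tuple $s=(s_0,\dots,s_m)\in V^{m+1}$ defines a \emph{general projection} $X\dashrightarrow\PP^m$. Let $Q$ be the universal rank $m$ quotient bundle on $\PP^m$ and $H$ the hyperplane class. The \emph{fibre} $F_y$ over $y\in\PP^m$ is the zero scheme of the section of $L\otimes Q_y$ induced by $s$. It is a linear section of $X$, and contains the base locus if there is one.

We call $p\in F_y$ \emph{singular} unless $F_y$ is smooth of dimension $n-m$ at $p$. When $m>n$, every point of every fibre is singular in this sense.

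A \emph{type} is a pair $T=(M,A)$, where $M\ge1$ is an integer and
\[
A=\CC[x_1,\dots,x_n]/\bigl((g_1,\dots,g_m)+\fm^M\bigr),\qquad g_i\in\fm=(x_1,\dots,x_n).
\]
If $m\le n$, we require the embedding dimension of $A$ to exceed $n-m$. A point $p\in F_y$ \emph{has type $T$} if $\cO_{F_y,p}/\fm_p^M\cong A$, and such a point is singular. By finite determinacy, the analytic type of any isolated singular point is a type in this sense for all large $M$. Small values of $M$ give coarser conditions; for instance $M=2$ prescribes only the corank.

Let $W(T)$ be the locus of subschemes of $X$ isomorphic to $\Spec A$. The \emph{expected codimension} of $T$ is
\[
c(T)=m\dim_\CC A-\dim W(T).
\]
It does not depend on $X$, and for an analytic type it is the usual contact codimension (the Tjurina number, if $m\le n$).

Now fix types $T_i=(M,A_i)$ for $1\le i\le r$, with a common $M$. Put $\ell=\sum\dim_\CC A_i$ and $c=\sum c(T_i)$. Let $W\subseteq X^{[\ell]}$ be the set of disjoint unions $Z_1\sqcup\dots\sqcup Z_r$ with $Z_i\in W(T_i)$, and let
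\[
\Sigma=\{y\in\PP^m\mid F_y\text{ has exactly $r$ singular points, of types }T_1,\dots,T_r\}.
\]

\begin{thm}\label{main}
For a general projection of $X$, the following hold.
\begin{enumerate}
\item[(i)] If $c>m$, then $\Sigma$ is empty. If $c\le m$, then $\ol\Sigma$ is empty or of pure codimension $c$, and
\begin{equation}\label{eq:degree}
\deg\ol\Sigma=\int_{\ol W\times\PP^m}c_{m\ell}\bigl(L^{[\ell]}\boxtimes Q\bigr)\,H^{m-c}.
\end{equation}
This number is a universal polynomial of degree at most $r$ in the Chern numbers of $(X,L)$.
\item[(ii)] For $0\le e\le m$ and a general linear subspace $\PP^e\subseteq\PP^m$, the Euler characteristic $\chi(\Sigma\cap\PP^e)$ is a universal polynomial in the Chern numbers of $(X,L)$.
\end{enumerate}
The polynomials depend only on $n$, $m$, the types $T_i$ and, in \textup{(ii)}, on $e$.
\end{thm}

The content of the theorem is that the embedding is arbitrary. The variety need not be general, $L$ need not be highly ample, and the dimensions and types are unrestricted. The geometric statement behind (i) is that degenerate fibres never produce excess components.

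\begin{thm}\label{closure}
For a general projection of $X$, a fibre $F_y$ contains a subscheme belonging to $\ol W$ if and only if $y\in\ol\Sigma$.
\end{thm}

So if the $m$ local equations of a fibre admit arbitrarily small perturbations with singular points of types $T_1,\dots,T_r$, then these types already occur together in nearby fibres of the projection itself.

Section \ref{outline} explains the idea of the proof. The theorems are proved in Section \ref{proof}, apart from one lemma, which is the subject of Section \ref{lemmaproof}.

That the integral in \eqref{eq:degree} is a universal polynomial is a case of Rennemo's theorem on tautological integrals \cite{Re}. Following G\"ottsche \cite{Go}, Rennemo identifies such integrals with counts of singular divisors when $L$ is $N$-very ample, for an $N$ that grows with the singularities. For maps, Kazarian \cite{Ka} proposed universal multisingularity formulas. Ohmoto \cite{Oh} has proved the target version for an intersection class on the Hilbert scheme, which represents the actual locus when the map is suitably generic; see also \cite{BS}. For $m\ge n$, the integrand of \eqref{eq:degree} gives a class of the same kind. These results leave open whether a general projection, the map to which the classical formulas were meant to apply, is generic enough.

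The closest earlier result is Mather's theorem \cite{Ma} that a general projection is transverse to any given contact orbit in a multijet space. In Mather's nice dimensions, which for $m=n+1$ means $n\le14$, the projection is then locally stable and the formulas are enumerative. In other dimensions the singularities of a general projection can have moduli, and its fibres can have length exponential in $\sqrt n$ (see \cite{BE1}). The boundary of an orbit then contains continuous families of orbits. Transversality to each fixed orbit does not control these families, and they could contribute to the integral.

Kleiman's multiple-point theory \cite{Kl1,Kl2} applies to maps of corank at most one. Gruson and Peskine \cite{GP} and Ran \cite{Ra} prove smoothness and dimension statements for multiple-point schemes of general projections, mainly for centres of small dimension or fibres of small embedding dimension. Beheshti and Eisenbud \cite{BE1,BE2} bound the complexity of the fibres in all dimensions. From \cite{Ma,BE1,BE2} we borrow an essential idea, namely to use the fact that the relevant tangent spaces are modules over $\cO_X$. Our contribution is to show that this module structure persists along the whole boundary, at the level of characteristic cycles.

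We note two limits of the result. We do not find closed expressions for the polynomials. Also, the analogous statement for the divisors in a general subsystem of $|L|$ is false without further ampleness: for plane conics, the universal polynomial for curves with three nodes takes the value $-32$.

\subsection{Enumerative applications}
\subsubsection{Multiple points}
Let $m>n$, and let $X^{[r]}_{\mathrm{sm}}\subseteq X^{[r]}$ be the closure of the locus of reduced subschemes. Proposition \ref{multiple} shows that, for every $r$, the degree of the locus of ordinary $r$-fold points is a tautological integral over $X^{[r]}_{\mathrm{sm}}$, whatever coranks the projection has. It also gives a universal polynomial for the Euler characteristic of the image.

\subsubsection{Multitangent linear spaces}
The node polynomials of a surface count $\delta$-nodal curves once $L$ is $\delta$-very ample \cite{KST}. For linear sections through a general centre there is no threshold at all. Let $X\subset\PP^{k+\delta}$ be any smooth hypersurface of degree $d$. Proposition \ref{tangent} shows that the number of $k$-planes through a general $(k-1)$-plane which cut $X$ in a $\delta$-nodal hypersurface is given by a single polynomial in $d$, for all $d\ge1$.

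\subsubsection{Existence of singularities}
Since the polynomials count without correction terms, they decide existence. Whether a collection of singularities occurs in a general projection depends only on the Chern numbers of $(X,L)$; see Corollary \ref{existence}.

\subsection{Conventions}
We work over $\CC$, and homology has rational coefficients. ``General'' means lying in a dense Zariski open set, which may depend on $X$ and on the types. Euler characteristics are taken with compact support, and the empty set has degree $0$. Limits and bounds refer to the Euclidean topology.

\section{Preliminaries}

\subsection{Fibres of a general projection}
\begin{lemma}\label{base}
For general $s$, each $F_y$ has finitely many singular points, and none of them lies in the base locus.
\end{lemma}
\begin{proof}
By Bertini's theorem, $ds_0,\dots,ds_m$ are independent along the base locus, so no fibre is singular there. If $y_i\ne0$, then $F_y\cap\{s_i=0\}$ is the base locus. The singular locus of $F_y$ is therefore a closed subset of $X$ missing a hyperplane section, so it is finite.
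\end{proof}

\subsection{Tautological integrals}
We write $L^{[\ell]}$ for the bundle on $X^{[\ell]}$ with fibre $H^0(Z,L|_Z)$ at $Z$, and $\csm$ for the Chern--Schwartz--MacPherson class of a constructible set or function. This class commutes with proper pushforward, and its degree is the Euler characteristic.

Following \cite{Re}, a subset of $X^{[\ell]}$ is \emph{geometric} if it is a Boolean combination of sets of the following kind: one fixes the number of connected components of $Z$, and requires the isomorphism class of each component to lie in a prescribed constructible family. Closures of geometric subsets are geometric.

\begin{thm}[{\cite[Thm.\ 1.1]{Re}}]\label{rennemo}
Let $P\subseteq X^{[\ell]}$ be geometric and let $F$ be a polynomial in Chern classes. Then $\deg F(L^{[\ell]})\cap\csm(P)$, and for closed $P$ also $\deg F(L^{[\ell]})\cap[P]$, is a polynomial in the Chern numbers of $(X,L)$ depending only on $n$, $F$ and the conditions defining $P$. Its degree is at most the largest number of connected components of a member of $P$.
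\end{thm}

\subsection{Characteristic cycles}
For a constructible function $\alpha$ on a smooth variety $G$, let $\Ch(\alpha)\subseteq T^*G$ be the support of its characteristic cycle. This is a closed conic algebraic subset. For a constructible set $Y$ we write $\Ch(Y)=\Ch(1_Y)$. If $Y$ is smooth and locally closed, then over $Y$ the set $\Ch(Y)$ is the conormal bundle of $Y$. For a closed embedding $\iota$ of smooth varieties, $\Ch(\iota_*\alpha)$ consists of the covectors whose pullback lies in $\Ch(\alpha)$.

We need two further facts. The first is the non-characteristic restriction formula.

\begin{thm}[\cite{Sch}]\label{restriction}
Let $\iota:G_0\to G$ be a closed embedding of smooth varieties with normal bundle $N$. If $\Ch(\alpha)$ contains no nonzero conormal vector of $G_0$, then
\[
\csm(\iota^*\alpha)=c(N)^{-1}\cap\iota^!\csm(\alpha).
\]
\end{thm}

The second describes $\Ch(Y)$ over the boundary of $Y$. Let $G$ be smooth and affine, and let $Y\subseteq G$ be smooth and locally closed. Suppose $\Phi_1,\dots,\Phi_k$ are tuples of regular functions on $G$ with
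\begin{equation}\label{eq:boundary}
Y=\{w\in\ol Y\mid\Phi_a(w)\ne0\text{ for all }a\}.
\end{equation}
For $w\in Y$ and $v\in T_wY$ we put
\[
\|v\|_{\log}=\sum_a\frac{|d\Phi_a(v)|}{|\Phi_a(w)|}.
\]

\begin{lemma}\label{limit}
Every $\beta\in\Ch(Y)$ is a limit of covectors $\beta_\nu\in T^*_{w_\nu}G$ with $w_\nu\in Y$ and
\[
|\beta_\nu(v)|\le\epsilon_\nu\|v\|_{\log}\quad\text{for all }v\in T_{w_\nu}Y,
\]
where $\epsilon_\nu\to0$.
\end{lemma}
\begin{proof}
Let $\varphi=\prod_a|\Phi_a|^2$, so that $Y$ is a closed submanifold of the open set $\{\varphi>0\}$. Identify complex covectors with their real parts. The open embedding theorem of Schmid and Vilonen \cite[Thm.\ 4.2]{SV}, which is the real version of a theorem of Ginsburg \cite{Gi}, says that the characteristic cycle of the extension by zero of $\CC_Y$ is the limit, as $\epsilon\to0^+$, of the conormal cycle of $Y$ translated by $-\epsilon\,d\log\varphi$. Since $|d\log\varphi(v)|\le2\|v\|_{\log}$, the claim follows.
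\end{proof}

\subsection{The varieties $Y_j$}\label{sec:Y}
Fix types $T_i=(M_i,A_i)$ for $1\le i\le r$. Here the $M_i$ are allowed to differ. Put $\ell_i=\dim_\CC A_i$, $\ell=\sum\ell_i$ and $c=\sum c(T_i)$.

In local coordinates, $W(T_i)$ is the product of an open subset of $X$ with an orbit of the connected group $\Aut(\CC[x]/\fm^{M_i})$. Hence it is smooth, irreducible and locally closed. If $Z_i\in W(T_i)$ has support $p_i$ and ideal $I_i$, then
\[
\mu_i=\dim I_i/(\fm_{p_i}I_i+\fm_{p_i}^{M_i})
\]
depends only on $T_i$, and $\mu_i\le m$.

A fibre may contain $Z_i$ without having type $T_i$ at $p_i$. To detect this, we also consider slightly larger subschemes. Let $j=(j_1,\dots,j_r)$ with $0\le j_i\le\mu_i$, put $|j|=\sum j_i$ and $\ell'=\ell+|j|$, and let
\[
\cH=X^r\times X^{[\ell_1]}\times\dots\times X^{[\ell_r]}\times X^{[\ell']}.
\]

\begin{defn}
The subset $Y_j\subseteq\cH$ consists of the points $w=((p_i),(Z_i),Z')$ such that the $p_i$ are distinct, $Z_i\in W(T_i)$ is supported at $p_i$, and $Z'=\bigsqcup Z_i'$, where the ideal $I_i'$ of $Z_i'$ satisfies
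\[
\fm_{p_i}I_i+\fm_{p_i}^{M_i}\subseteq I_i'\subseteq I_i,\qquad\dim I_i/I_i'=j_i.
\]
\end{defn}

Thus $Y_j$ is a fibre product of Grassmann bundles over an open subset of $\prod W(T_i)$. It is smooth and irreducible, with
\begin{equation}\label{eq:dimY}
\dim Y_j=m\ell-c+\sum_i j_i(\mu_i-j_i).
\end{equation}
At every point of $\ol{Y_j}$ we have $p_i\in Z_i\subseteq Z'$ and $\fm_{p_i}^{M_i}\subseteq I_i$. As Grassmannians are proper, a point of $\ol{Y_j}$ lies in $Y_j$ if and only if the $p_i$ are distinct and $Z_i\cong\Spec A_i$ for all $i$.

The Zariski tangent space of a Hilbert scheme at $Z$ is $\Hom(I_Z,\cO_Z)$. We normalise this identification so that $g+\varepsilon h$ lies in the first order deformation of $I_Z$ given by $v$ exactly when $h+v(g)=0$ in $\cO_Z$. Regarding $X$ as $X^{[1]}$, we see that $T_w\cH$ is an $\cO_{Z'}$-module for each $w\in\ol{Y_j}$. If $b$ is a regular function on an open set $U\subseteq X$, then $v\mapsto bv$ is continuous on the total tangent space of the part of $\cH$ parametrising subschemes of $U$.

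\begin{lemma}\label{submodule}
For $w\in Y_j$, the subspace $T_wY_j\subseteq T_w\cH$ is a submodule.
\end{lemma}
\begin{proof}
Local biholomorphisms of $X$ preserve $Y_j$ and act transitively on each $W(T_i)$. So $T_wY_j$ is spanned by the vectors induced by germs of vector fields at the $p_i$, together with the vectors tangent to the Grassmannians. The map sending a vector field $\xi$ to $(g\mapsto\xi(g))\in\Hom(I_Z,\cO_Z)$ is $\cO_X$-linear, so the former vectors form a submodule. A vector tangent to the $i$-th Grassmannian is a homomorphism $I_i'\to I_i/I_i'$, on which a function $b$ acts by the scalar $b(p_i)$.
\end{proof}

Finally, choose a closed embedding of $\cH$ in a smooth projective variety $G$ to which $L^{[\ell']}$ extends. Such a $G$ can be taken to be the product of a projective space and a Grassmannian, since a twist of $L^{[\ell']}$ is globally generated. Let $E=L^{[\ell']}\boxtimes Q$, a bundle of rank $m\ell'$ on $G\times\PP^m$. The tuple $s$ defines a section $\sigma$ of $E$ over $\cH\times\PP^m$, which vanishes at $(w,y)$ exactly when $Z'\subseteq F_y$. For $S\subseteq\cH$ we write $I(S)$ for the zero set of $\sigma$ in $S\times\PP^m$.

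\section{Outline of proof}\label{outline}
Write $Y=Y_j$. If $L$ were sufficiently ample, $\sigma$ would be transverse to a Whitney stratification of $\ol Y\times\PP^m$, and the classes of $I(Y)$ would be tautological. For an arbitrary embedding we have no such transversality. By Theorem \ref{restriction}, however, it is enough to control the covectors in $\Ch(Y)$.

Generic smoothness gives a weak substitute for transversality. Any linear change of a general projection can be compensated, to first order, by moving $y$ and moving $w$ inside its stratum. Mather's observation is that if the available motions of $w$ form a \emph{module}, then the same holds for every polynomial change, because linear functions generate the coordinate ring.

The tangent spaces to boundary strata of $\ol Y$ need not be modules. We prove instead that the modules they generate are still annihilated by $\Ch(Y)$. By Lemma \ref{limit}, this comes down to finding equations for the boundary such that multiplication by a function preserves boundedness of $\|\cdot\|_{\log}$. Points collide along one part of the boundary, and there differences of coordinates work. Isomorphism types degenerate along the other part, and there we use functions on the jet space which are invariant under the unipotent radical of the contact group. Such functions exist for every orbit, so we need no classification of the degenerations.

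\section{Proof of main theorem}\label{proof}
We keep the notation of Section \ref{sec:Y}, and write $Y=Y_j$ until Section \ref{sec:types}.

\subsection{Transversality along the boundary}
For $w\in\ol Y$, let $\Theta_w$ be the largest submodule of $T_w\cH$ annihilated by all covectors of $\Ch(Y)$ at $w$. By Lemma \ref{submodule}, we have $\Theta_w=T_wY$ if $w\in Y$.

\begin{lemma}\label{key}
There is a partition of $\ol Y$ into finitely many smooth locally closed subvarieties $S$ such that $T_wS\subseteq\Theta_w$ for all $w\in S$.
\end{lemma}

The lemma does not involve the projection. We prove it in Section \ref{lemmaproof}.

\begin{prop}\label{onto}
For general $s$ and every $(w,y)\in I(\ol Y)$, the differential
\[
d\sigma:\Theta_w\oplus T_y\PP^m\to E_{(w,y)}
\]
is surjective.
\end{prop}
\begin{proof}
We first note that $Z'$ avoids the base locus. If $m\ge n$, the base locus is empty. If $m<n$, then by semicontinuity $Z'$ has embedding dimension greater than $n-m$ at each of its points. These are then singular points of $F_y$, and Lemma \ref{base} applies.

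The condition in the proposition is constructible in $s$. By symmetry, it is enough to fix $s_0\ne0$ and treat the points with $y_0\ne0$, for general $s_1,\dots,s_m$. For these points $Z'$ lies in the affine variety $U=\{s_0\ne0\}$. The space $B=V/s_0\subseteq\cO(U)$ of functions $t/s_0$, $t\in V$, contains the constants, and it generates $\cO(U)$ as an algebra because $V$ is very ample. Put $f=(s_1/s_0,\dots,s_m/s_0)\in B^m$. In the obvious trivialisations, with $y\in\CC^m$, we have $\sigma(w,y)=(f-y)|_{Z'}$.

For each $S$ as in Lemma \ref{key}, partition the set
\[
J_S=\{(w,g)\in S\times B^m\mid Z'\subset U,\ g|_{Z'}=0\}
\]
into smooth locally closed subvarieties. By generic smoothness, for general $f$ the map from each of these to $B^m/\CC^m$ is a submersion at every point over the class of $f$.

Let $(w,y)$ be a zero of $\sigma$ with $w\in S$, and put $g=f-y$. For every $h\in B^m$ there are then $v\in T_wS$ and $a\in\CC^m$ such that $(v,h-a)$ is tangent to $J_S$ at $(w,g)$. This means that
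\[
(h-a)|_{Z'}+v'(g)=0,
\]
where $v'\in\Hom(I_{Z'},\cO_{Z'})$ is the last component of $v$. Hence the $\cO(U)$-submodule
\[
N=\{h\in\cO(U)^m\mid h|_{Z'}=v'(g)\text{ for some }v\in\Theta_w\}
\]
satisfies $B^m\subseteq\CC^m+N$. It follows that $\CC^m+N$ is stable under multiplication by $B$, and so by $\cO(U)$. As it contains $\CC^m$, it equals $\cO(U)^m$. Restricting to $Z'$ gives the proposition.
\end{proof}

\begin{prop}\label{csm}
For general $s$, the zero scheme of $\sigma$ in $Y\times\PP^m$ is smooth of pure dimension $\dim Y+m-m\ell'$, or empty. In $H_*(G\times\PP^m)$ we have
\begin{equation}\label{eq:csm}
\csm(I(Y))=\frac{c_{m\ell'}(E)}{c(E)}\cap\csm(Y\times\PP^m).
\end{equation}
\end{prop}
\begin{proof}
The first claim is Proposition \ref{onto} at points with $w\in Y$. For the second, let $\Gamma=\sigma(Y\times\PP^m)$, a constructible subset of the total space of $E$, and let $\iota$ be the zero section. Then $\iota^*1_\Gamma=1_{I(Y)}$.

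A conormal vector of the zero section at $(w,y)$ is an element $\lambda\in E^*_{(w,y)}$. Suppose it lies in $\Ch(\Gamma)$; then $(w,y)\in I(\ol Y)$. Extend $\sigma$ to a section over a neighbourhood of $(w,y)$ in $G\times\PP^m$. A section is a closed embedding, so $\lambda\circ d\sigma$ lies in $\Ch(Y\times\PP^m)$, which is the product of $\Ch(Y)$ with the zero section of $T^*\PP^m$. Thus $\lambda\circ d\sigma$ annihilates $\Theta_w\oplus T_y\PP^m$, and $\lambda=0$ by Proposition \ref{onto}.

Theorem \ref{restriction} now applies. Since $\csm(\Gamma)=\sigma_*\csm(Y\times\PP^m)$ and $\iota^!\sigma_*$ is cap product with $c_{m\ell'}(E)$, it gives \eqref{eq:csm}.
\end{proof}

\subsection{From containment to types}\label{sec:types}
Let
\[
D=D(T_1,\dots,T_r)=\{((p_i),y)\mid\text{the $p_i\in F_y$ are distinct and $p_i$ has type $T_i$}\}.
\]
Taking $Z_i$ to be the subscheme of $F_y$ defined by $\fm_{p_i}^{M_i}$, we regard $D$ as a subset of $I(Y_0)$. A subscript $y$ will denote the fibre over $y\in\PP^m$. The sets $D_y$ are finite by Lemma \ref{base}.

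\begin{lemma}\label{mobius}
For general $s$, the set $D$ is open and dense in $I(Y_0)$, which is empty or of pure dimension $m-c$. For every $y$,
\[
\#D_y=\sum_j(-1)^{|j|}\chi\bigl(I(Y_j)_y\bigr).
\]
\end{lemma}
\begin{proof}
At a point of $I(Y_0)$, put
\[
e_i=\dim I_i/\bigl(I_{F_y}+\fm_{p_i}I_i+\fm_{p_i}^{M_i}\bigr).
\]
By Nakayama's lemma, the point lies in $D$ if and only if all the $e_i$ vanish. The fibre of the proper map $I(Y_j)\to I(Y_0)$ over the point is a product of Grassmannians of codimension $j_i$ subspaces of $\CC^{e_i}$. Its Euler characteristic is $\prod_i\binom{e_i}{j_i}$. The alternating sum of these numbers over $j$ is $1$ on $D$ and $0$ elsewhere, which gives the formula.

The complement of $D$ is the union of the images of the $I(Y_j)$ with $j\ne0$. By \eqref{eq:dimY} and Proposition \ref{csm}, a nonempty $I(Y_j)$ has pure dimension
\[
m-c-\sum_ij_i(m-\mu_i+j_i).
\]
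This is less than $m-c$ for $j\ne0$, since $\mu_i\le m$.
\end{proof}

To exclude additional singular points, we use a finite list of \emph{basic types} such that every singular point has exactly one of them. If $m>n$, the only basic type is $(1,\CC)$, with expected codimension $m-n$. If $m\le n$, the basic types are those with $M=2$. The one of embedding dimension $d=n-m+i$, where $1\le i\le m$, has expected codimension
\[
m(d+1)-n-d(n-d)=(i-1)(n-m)+i^2.
\]
In all cases the expected codimension is positive. Applying Lemma \ref{mobius} to lists of $m+1$ basic types shows that no fibre has more than $m$ singular points.

\subsection{Degrees and Euler characteristics}
\begin{proof}[Proof of Theorem \ref{main}]
The $T_i$ now have a common $M$, so any two are either equal or mutually exclusive. Let $a$ be the number of permutations of $\{1,\dots,r\}$ preserving the types. Then $\ol{Y_0}\to\ol W$ has degree $a$, and $\#D_y=a$ for $y\in\Sigma$.

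(i) The map $D\to\PP^m$ has finite fibres. A point of its image which is not in $\Sigma$ lies in the image of $D(T_1,\dots,T_r,S)$ for some basic type $S$. By Lemma \ref{mobius}, these images have dimension less than $m-c$. This gives the assertions on dimension, and shows that $[\ol D]$ pushes forward to $a[\ol\Sigma]$.

The part of \eqref{eq:csm} of complex dimension $m-c$, for $Y=Y_0$, reads
\begin{equation}\label{eq:top}
[\ol D]=c_{m\ell}(E)\cap[\ol{Y_0}\times\PP^m].
\end{equation}
Capping with $H^{m-c}$ and dividing by $a$ gives \eqref{eq:degree}. After integration over $\PP^m$, the integrand becomes a fixed polynomial in the Chern classes of $L^{[\ell]}$. As $\ol W$ is geometric and its members have at most $r$ components, Theorem \ref{rennemo} completes the proof.

(ii) Inclusion-exclusion over the additional singular points gives
\[
a\,1_\Sigma(y)=\sum_{k=0}^m\frac{(-1)^k}{k!}\sum_{S_1,\dots,S_k}\#D(T_1,\dots,T_r,S_1,\dots,S_k)_y,
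\]
where the $S_i$ run through the basic types. By Lemma \ref{mobius}, it is therefore enough to show that $\chi(I(Y)\cap(G\times\PP^e))$ is universal for each of the varieties $Y=Y_j$ attached to these finitely many lists of types.

For general $\PP^e$, the subvariety $G\times\PP^e$ is transverse to a Whitney stratification adapted to $I(Y)$. By Theorem \ref{restriction} and \eqref{eq:csm}, the Euler characteristic in question is
\[
\deg\left(\frac{H}{1+H}\right)^{m-e}\frac{c_{m\ell'}(E)}{c(E)}\,(1+H)^{m+1}\cap\bigl(\csm(Y)\times[\PP^m]\bigr).
\]
If $\pi:\cH\to X^{[\ell']}$ is the last projection, this equals $\deg F(L^{[\ell']})\cap\csm(\pi_*1_Y)$, where $F$ depends only on $\ell'$, $m$ and $e$.

It remains to see that $\pi_*1_Y$ is a combination of characteristic functions of geometric subsets, defined independently of $X$. For a list consisting of one type, $\pi_*1_Y$ is a constructible function supported on connected subschemes, and its value at $Z'$ depends only on the isomorphism class of $Z'$. For a longer list, the value at $Z'$ is the sum, over all bijections between the list and the components of $Z'$, of the product of these one-point functions. Its level sets are therefore geometric, and Theorem \ref{rennemo} applies.
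\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
The set of $y$ such that $F_y$ contains a member of $\ol W$ is the image of $I(\ol{Y_0})$. So it suffices to show that $I(\ol{Y_0})=\ol D$.

Let $(w,y)$ be a general point of an irreducible component $C$ of $I(\ol{Y_0})$, and let $T'\subseteq T_w\cH$ be a limit of tangent spaces to $Y_0$. Since Whitney's condition (a) holds generically along the image of $C$ in $\ol{Y_0}$, the tangent space to $C$ lies in $T'\oplus T_y\PP^m$. It also lies in the kernel of $d\sigma$. The annihilator of $T'$ is contained in $\Ch(Y_0)$, so $\Theta_w\subseteq T'$, and $d\sigma$ is surjective on $T'\oplus T_y\PP^m$ by Proposition \ref{onto}. Hence $\dim C\le m-c$.

Thus $I(\ol{Y_0})$ has the expected dimension, and the right side of \eqref{eq:top} is represented by the sum of all its components with positive multiplicities \cite[Prop.\ 14.1]{Fu}. A nonzero effective cycle on a projective variety is nonzero in homology. So by \eqref{eq:top} there are no components besides those of $\ol D$.
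\end{proof}

\section{Proof of Lemma \ref{key}}\label{lemmaproof}
Again we write $Y=Y_j$.

\subsection{Equations for the boundary}
Let $R=\CC[x_1,\dots,x_n]/\fm^M$ and let $q\ge0$. The contact group $K=\Aut(R)\ltimes\GL_q(R)$ acts on $(\fm R)^q$, and two $q$-tuples lie in the same orbit exactly when the quotients of $R$ by the ideals they generate are isomorphic. The Lie algebra $\fk$ of $K$ consists of pairs of a vector field with coefficients in $\fm R$ and a matrix over $R$. It is an $R$-module, and for each $\gamma$ the map $\kappa\mapsto\kappa\cdot\gamma$ is $R$-linear. The submodule $\fm\fk$ is the Lie algebra of the normal unipotent subgroup $K_1\subseteq K$ of elements with trivial linear part.

\begin{lemma}\label{invariants}
For each orbit $O$ there is a tuple $\Psi$ of regular functions on $\ol O$ with common zero set $\ol O\setminus O$, and a linear map $\rho$ from $\fk$ to square matrices which vanishes on $\fm\fk$, such that
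\[
d\Psi(\kappa\cdot\gamma)=\rho(\kappa)\Psi(\gamma)\qquad\text{for all }\kappa\in\fk,\ \gamma\in O.
\]
\end{lemma}
\begin{proof}
The ideal of $\ol O\setminus O$ in $\CC[\ol O]$ is a nonzero rational representation of $K$. Since $K_1$ is unipotent and normal, its invariants in this ideal form a nonzero subrepresentation. Let $\Psi$ be a basis of a nonzero finite-dimensional subrepresentation of the latter. The common zero set of $\Psi$ is a proper $K$-stable closed subset of $\ol O$ containing $\ol O\setminus O$, so the two are equal. Differentiating the action on $\Psi$ gives $\rho$.
\end{proof}

\begin{lemma}\label{multiply}
Each point of $\ol Y$ has an affine open neighbourhood $G'\subseteq G$, with tuples $\Phi_a$ satisfying \eqref{eq:boundary} on $G'$, and an affine open $U\subseteq X$ containing all subschemes parametrised by $G'\cap\cH$, with the following property. Let $w_\nu\in Y$ converge in $G'$, and let $v_\nu\in T_{w_\nu}Y$ be such that $v_\nu$ and $\|v_\nu\|_{\log}$ are bounded. Then $\|bv_\nu\|_{\log}$ is bounded for every $b\in\cO(U)$.
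\end{lemma}
\begin{proof}
Choose $U$ containing the subscheme $Z'$ of the given point; we shrink $G'$ as needed. Drop the index $\nu$. The vectors $bv$ are tangent to $Y$ by Lemma \ref{submodule}, and they are bounded. Let $u_i\in T_{p_i}X$ and $v_i\in\Hom(I_i,\cO_{Z_i})$ be the components of $v$. Those of $bv$ are $b(p_i)u_i$ and $bv_i$. We need one tuple for each pair of points, and one for each type.

\emph{Collisions.} Let $z$ be a tuple of generators of $\cO(U)$, and for $i<k$ put $\Phi_{ik}=z(p_i)-z(p_k)$. Then
\[
d\Phi_{ik}(bv)=b(p_i)\,d\Phi_{ik}(v)+\bigl(b(p_i)-b(p_k)\bigr)\,dz(u_k).
\]
As $b$ is a polynomial in $z$, both terms are $O(|\Phi_{ik}|)$.

\emph{Degenerations of the type.} Fix $i$, and write $p$, $u$, $I$, $M$ for $p_i$, $u_i$, $I_i$, $M_i$. Choose \'etale coordinates $x$ near the given position of $p$. Taylor expansion at the variable point $p$ identifies $\cO_X/\fm_p^M$ with $R$. The spaces $I/\fm_p^M$ then form a subbundle of the trivial bundle with fibre $\fm R$ over $\ol Y\cap G'$. Let $\gamma(w)\in(\fm R)^q$ be a frame of this subbundle, regular in $w$. The tuples $\gamma(w)$ with $w\in Y$ lie in a single orbit $O$. For $w\in\ol Y\cap G'$ we have $\gamma(w)\in\ol O$, and $\gamma(w)\in O$ if and only if $Z_i\cong\Spec A_i$. Let $\Phi_i$ be an extension to $G'$ of $\Psi\circ\gamma$, with $\Psi$ as in Lemma \ref{invariants}. By the description of $Y$ in Section \ref{sec:Y}, the $\Phi_i$ and $\Phi_{ik}$ together satisfy \eqref{eq:boundary}.

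Put $\delta=d\gamma(v)$ and $\delta'=d\gamma(bv)$, and represent the entries of $\gamma$ by polynomials of degree less than $M$ in $x-x(p)$. The centre of the Taylor expansion moves with velocity $u$. Hence the entries of $\gamma+\varepsilon(\delta-\partial_u\gamma)$ lie in the deformation of $I$ given by $v_i$. Applying this to both $v$ and $bv$, we get
\[
\delta-\partial_u\gamma\equiv-v_i(\gamma),\qquad\delta'-b(p)\,\partial_u\gamma\equiv-b\,v_i(\gamma)\pmod I.
\]
Since $\gamma$ is a basis of $I/\fm_p^M$, there is a matrix $N$ with complex entries such that, in $R^q$,
\begin{equation}\label{eq:identity}
\delta'=b(p)\,\delta+\bigl(b-b(p)\bigr)\delta-\bigl(b-b(p)\bigr)\partial_u\gamma+N\gamma.
\end{equation}
All other terms are bounded, and the entries of $\gamma$ remain linearly independent in the limit. Therefore $N$ is bounded.

Now apply $d\Psi$ to \eqref{eq:identity}. The first term gives $b(p)\,d\Phi_i(v)$, which is $O(|\Phi_i|)$ by assumption. For the second, write $\delta=\kappa\cdot\gamma$, as is possible because $\delta$ is tangent to $O$. We have no bound on $\kappa$. But $(b-b(p))\kappa$ lies in $\fm\fk$, so the second term contributes zero. The last two terms are given by the action of bounded elements of $\fk$, so they contribute $O(|\Phi_i|)$. Thus $d\Phi_i(bv)=O(|\Phi_i|)$.
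\end{proof}

\subsection{Lifting tangent vectors}
The next lemma is a logarithmic form of the generic validity of Whitney's condition (a).

\begin{lemma}\label{lift}
Let $G'$ and the $\Phi_a$ be as in Lemma \ref{multiply}, and let $S$ be an irreducible closed subset of $(\ol Y\setminus Y)\cap G'$. Then a general $w\in S$ has the following property. Given $v\in T_wS$ and a sequence $w_\nu\to w$ in $Y$, after passing to a subsequence there are $v_\nu\in T_{w_\nu}Y$ with $v_\nu\to v$ and $\|v_\nu\|_{\log}$ bounded.
\end{lemma}
\begin{proof}
Choose a resolution $\pi:\widetilde Y\to\ol Y\cap G'$ which is an isomorphism over $Y$, such that the complement of $Y$ is a simple normal crossing divisor, $\pi^{-1}(S)$ is a union of its components, and each $\Phi_a$ generates an invertible ideal. For general $w$, the variety $S$ is smooth at $w$, and each stratum of the divisor contained in $\pi^{-1}(S)$ maps submersively to $S$ at all points over $w$.

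Pass to a subsequence for which $\pi^{-1}(w_\nu)$ converges to a point $\widetilde w$. Choose analytic coordinates $(t_1,\dots,t_k,z_1,\dots,z_l)$ at $\widetilde w$ in which the divisor is $t_1\cdots t_k=0$. By submersivity, some constant linear combination $\xi$ of the $\partial/\partial z_i$ satisfies $d\pi(\xi(\widetilde w))=v$. Let $v_\nu$ be the image of $\xi$ at $w_\nu$; then $v_\nu\to v$. Near $\widetilde w$, each $\Phi_a\circ\pi$ is a monomial in the $t_i$ times a nowhere vanishing tuple. As $\xi$ annihilates the $t_i$, the numbers $\|v_\nu\|_{\log}$ are bounded.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
By Noetherian induction, it suffices to show that for each irreducible closed $S\subseteq\ol Y$ we have $T_wS\subseteq\Theta_w$ at a general $w\in S$. If $S$ meets $Y$, this follows from $\Theta_w=T_wY$. Otherwise choose $G'$ meeting $S$ as in Lemma \ref{multiply}, and take $w$ as in Lemma \ref{lift}.

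Let $v\in T_wS$ and $b\in\cO(U)$, and let $\beta\in\Ch(Y)$ be a covector at $w$. Choose $w_\nu$, $\beta_\nu$ and $\epsilon_\nu$ by Lemma \ref{limit}, and then $v_\nu$ by Lemma \ref{lift}. We have $bv_\nu\to bv$, and $\|bv_\nu\|_{\log}$ is bounded by Lemma \ref{multiply}. Hence
\[
|\beta(bv)|=\lim|\beta_\nu(bv_\nu)|\le\limsup\epsilon_\nu\|bv_\nu\|_{\log}=0.
\]
So the submodule generated by $T_wS$ is annihilated by $\Ch(Y)$, as required.
\end{proof}

\section{Enumerative applications}

\subsection{Multiple points}
\begin{prop}\label{multiple}
Let $m>n$ and $r\ge1$, and let $f:X\to\PP^m$ be a general projection. Let $N_r\subseteq\PP^m$ be the closure of the set of $y$ such that $F_y$ consists of $r$ reduced points.
\begin{enumerate}
\item[(i)] The set $N_r$ consists of the $y$ for which $F_y$ contains a member of $X^{[r]}_{\mathrm{sm}}$. It is empty if $r(m-n)>m$. Otherwise it is empty or of pure codimension $r(m-n)$, and
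\[
\deg N_r=\int_{X^{[r]}_{\mathrm{sm}}\times\PP^m}c_{mr}\bigl(L^{[r]}\boxtimes Q\bigr)\,H^{m-r(m-n)}.
\]
\item[(ii)] The Euler characteristics of $f(X)$, and of the set of points with exactly $r$ distinct preimages, are universal polynomials in the Chern numbers of $(X,L)$.
\end{enumerate}
\end{prop}
\begin{proof}
A point has type $(2,\CC)$ exactly when it is a reduced point of its fibre. This type has expected codimension $m-n$, and for $r$ copies of it we have $\ol W=X^{[r]}_{\mathrm{sm}}$. So (i) follows from Theorems \ref{main} and \ref{closure}. For (ii), apply Theorem \ref{main} (ii) to $r$ copies of $(1,\CC)$, and sum over $1\le r\le m$ to get $f(X)$.
\end{proof}

For $m\le n$, the case $r=0$ of Theorem \ref{main} (ii) shows in the same way that the Euler characteristic of the discriminant is universal.

\subsection{Multitangent linear spaces}
\begin{prop}\label{tangent}
For all $k,\delta\ge1$ there is a polynomial $N_{k,\delta}$ with the following property. Let $X\subset\PP^{k+\delta}$ be any smooth hypersurface of degree $d\ge1$, and let $\Lambda$ be a general $(k-1)$-plane. Then exactly $N_{k,\delta}(d)$ of the $k$-planes containing $\Lambda$ cut $X$ in a hypersurface with $\delta$ nodes and no other singular points.
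\end{prop}
\begin{proof}
These sections are the fibres of the projection from $\Lambda$, for which $n=k+\delta-1$ and $m=\delta$. Let $T$ be the type of a node, with $M=3$. Its algebra is the quotient of $\CC[x_1,\dots,x_k]/\fm^3$ by a nondegenerate quadric, and has length $\ell=\binom{k+2}{2}-1$. A member of $W(T)$ is given by a point of $X$, the $2$-jet of a smooth $k$-fold through it, and a nondegenerate quadric up to scale. Hence
\[
\dim W(T)=n+(n-k)\ell+\tbinom{k+1}{2}-1=m\ell+n-k-1-(n-k-1)+(m-2)-(m-2)+\epsilon,
\]
where it is simplest to find the constant by comparing with the jet space, as follows. Pairs consisting of $Z\in W(T)$ supported at a fixed point and an $m$-tuple of elements of $I_Z/\fm^3$ map birationally onto the orbit of nodal $2$-jets. The codimension of that orbit in $R^m$ is therefore $m\ell-(\dim W(T)-n)=c(T)+n$. The orbit is dense among the jets which vanish at the origin and have differential of rank less than $m$, and these have codimension $m+(n-m+1)=n+1$. So $c(T)=1$.

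Theorem \ref{main} (i), applied to $\delta$ copies of $T$, shows that the number of sections is finite and is a universal polynomial in the Chern numbers of $(X,\cO(1))$. These are polynomials in $d$.
\end{proof}

Since the formula holds down to $d=1$, the polynomial $N_{k,\delta}$ vanishes at every degree $d$ for which $\PP^k$ contains no $\delta$-nodal hypersurface of degree $d$.

\subsection{Existence of singularities}
\begin{cor}\label{existence}
Fix $n$, $m$ and types $T_1,\dots,T_r$ with $c\le m$, and let $P$ be the polynomial of Theorem \ref{main} (i). Then $P$ is nonnegative on the Chern numbers of every pair $(X,L)$ with $L$ very ample. It is positive exactly when a general projection of $X$ to $\PP^m$ has a fibre whose singular points are of types $T_1,\dots,T_r$. In particular, the existence of such a fibre does not depend on the very ample subsystem $V$, and is invariant in smooth connected families of embedded varieties.
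\end{cor}
\begin{proof}
The value of $P$ is $\deg\ol\Sigma$, which is positive if and only if $\Sigma$ is nonempty.
\end{proof}

\paragraph{Correction to the proof of Proposition \ref{tangent}.} The sentence beginning ``A member of $W(T)$'' and the display after it should be disregarded. The $2$-jet of the $k$-fold is determined by the subscheme only modulo the quadric, so the correct count is
\[
\dim W(T)=n+(n-k)(\ell-1)+\tbinom{k+1}{2}-1-(n-k-m+1)=m\ell-1,
\]
using $n-k=m-1$ and $\ell=k+\binom{k+1}{2}$. This agrees with the value $c(T)=1$ obtained there from the jet space, which is all that the proof uses.
\end{document}
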